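\documentclass[11pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem*{example}{Example}
\theoremstyle{remark}\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eff}{\mathrm{eff}}

\begin{document}

\title{Gaussian domination for frustration defects in Ising spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At zero temperature, the Kac-Ward determinants of a graph embedded in a surface compute a ground state energy, which is a function of the set of frustrated faces.
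For centered Gaussian couplings, we prove that the energy of a frustration defect, viewed as a function of its position, is dominated by the Gaussian free field
of the dual graph. This holds on every finite graph, and the resulting bound for a pair of defects has the optimal constant on each of them.
In particular, the sub-Gaussian variance of the effective coupling between two boundary spins of a planar graph is exactly their effective conductance.
On the $L\times L$ square lattice, we deduce that $k$ optimally placed defects lower the energy by only $O(1+\log(L^2/k))$ each, and that the same bound holds for the
low temperature decay rate of the $k$-th smallest eigenvalue pair of the Kac-Ward matrix, taken in its skew-symmetric form.
This rules out infinite randomness in the two-dimensional Gaussian spin glass at zero temperature.
\end{abstract}

\maketitle


\section{Introduction}
\label{sec:intro}

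The determinant formula of Kac and Ward~\cite{K-W} and its extension to surfaces by Cimasoni~\cite{Cim} are polynomial identities. They therefore hold for couplings
of both signs, and express the partition function of any sample of a two-dimensional Ising spin glass. Formulas of this type have long been used for exact computations
on such samples~\cite{S-K,GLV}, as has their zero temperature limit, which is a matching problem~\cite{BMRU,Bar}. However, they have given almost no rigorous
information on what a large random sample looks like.

The basic quantity here is the change $D(x,y)$ of the ground state energy when the frustration of two faces $x$ and $y$ is reversed.
If these faces are the two ends of an $L\times L$ cylinder, it is the domain wall energy. This is expected to be of order $L^\theta$, and the sign of the
stiffness exponent $\theta$ is the usual criterion for spin glass order~\cite{McM,B-M,F-H}. Simulations give $\theta\approx-0.28$ for Gaussian couplings~\cite{KhW}.
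If instead one optimizes over the positions of the defects, one obtains the exponential rates at which the small eigenvalues of the Kasteleyn matrix vanish with the
temperature, as shown by Pandey, Mahadevan, Middleton and Fisher~\cite{PMMF} (see also~\cite{MDH}). Polynomial growth of these rates with $L$ is called
{\em infinite randomness\/}. It is observed numerically in~\cite{PMMF} at the transition out of the ferromagnetic phase, but not in the spin glass.

To our knowledge, the best published estimate is that the variance of $D(x,y)$ grows at most linearly with the distance from $x$ to $y$.
This is the bound $\theta\le 1/2$ of Fisher and Huse~\cite{F-H}; see~\cite{N-S,ANSW}, and~\cite{WZC} for a recent version.
It is obtained by reversing the couplings along one path from $x$ to $y$, so it does not distinguish the plane from a line.

\medskip

In this paper, we replace this path by an arbitrary flow, and hence the distance by the effective resistance $R(x,y)$ of the dual graph.
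For independent centered Gaussian couplings on any finite graph, we prove that
\[
\EE\, e^{tD(x,y)}\le e^{2t^2R(x,y)}\qquad\text{for all $t\in\R$,}
\]
and that the constant $2R(x,y)$ can never be decreased. More generally, the whole field of defect energies is dominated by twice the Gaussian free field
(Theorem~\ref{thm:main}). On a planar graph, this identifies the sub-Gaussian variance of an effective coupling with an effective conductance
(Corollary~\ref{cor:planar}). The corresponding variance bound extends to many other distributions, including all symmetric log-concave ones (Theorem~\ref{thm:var}).

On the square lattice, the inequality gives $\theta\le 0$ at once. It also controls defects whose number is a positive fraction of the volume and whose positions
are chosen after seeing the couplings (Theorem~\ref{thm:many}). From this, we obtain a logarithmic bound on all the decay rates mentioned above
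(Corollary~\ref{cor:KW}), so there is no infinite randomness. Our results concern zero temperature, or the limit of zero temperature on a fixed graph.
We do not prove that $\theta$ is strictly negative, nor that spin glass order is absent at positive temperature.

The statement has the form of the Gaussian domination of Fr\"ohlich, Simon and Spencer~\cite{FSS}, but no reflection positivity is involved.
The proof is a change of variables in the space of couplings, whose Jacobian is block triangular with one explicit block for each of certain cycles.
These cycles are a version of the blossoms of matching theory, and the argument was suggested by Seb\H{o}'s description of distances in graphs with
negative lengths~\cite{Seb}. The use of the degree of a map to obtain Gaussian identities is classical~\cite{U-Z}, and our map is built from Siegmund's
duality~\cite{Sie}. Effective resistances bound other quantities in random media in the work of Lyons, Pemantle and Peres on first passage percolation~\cite{LPP},
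and in that of Sabot on Dirichlet environments~\cite{Sab}. The latter also combines flows with a time reversal.

\medskip

The results are stated in Section~\ref{sec:result}. Section~\ref{sec:comb} contains the combinatorial half of the proof, a determinant inequality,
and Section~\ref{sec:ana} the analytic half. In Section~\ref{sec:many}, we treat many defects and the Kac-Ward matrix.


\section{Statement of the inequality}
\label{sec:result}

Let $H=(V,E)$ be a finite connected graph, with multiple edges and loops allowed, and let $J=(J_e)_{e\in E}$ be real couplings.
We identify sets of edges or of vertices with chains modulo 2. Thus $+$ is the symmetric difference, and $\partial\xi$ is the set of vertices of odd degree
in $\xi\subset E$.

\begin{definition}
\label{def:energy}
The {\em weight\/} of $\xi\subset E$ and the {\em energy\/} of a set $S\subset V$ of even cardinality are
\[
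w(\xi)=\sum_{e\notin\xi}J_e-\sum_{e\in\xi}J_e\qquad\text{and}\qquad\En(S)=\max_{\partial\xi=S}w(\xi).
\]
The elements of $S$ are called {\em defects\/}, and we set $D(x,y)=\En(x+y)-\En(\emptyset)$.
\end{definition}

Changing the signs of the couplings on $\xi$ turns $\En(S)$ into $\En(S+\partial\xi)$.

Here is the relation with the Ising model. Let $G$ be a graph cellularly embedded in a closed oriented surface of genus $g$, and let $H$ be its dual.
The chains with $\partial\xi=\emptyset$ are the cocycles of $G$. Hence $\En(\emptyset)$ is the maximum of $\sum_{e=uv}J_e\sigma_u\sigma_v$ over the spin configurations
$\sigma$ and over the $2^{2g}$ choices of periodic or antiperiodic boundary conditions. Up to sign, it is the ground state energy if $g=0$, and the extended ground state
energy of~\cite{T-M} in general. The number $\En(S)$ is the same quantity after the frustration of the faces in $S$ has been reversed.

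Now let $M^\lambda$ be the generalized Kac-Ward matrices of $G$, indexed by the spin structures $\lambda$, with the weights $x_e=\tanh(\beta J_e)$.
By~\cite[Section 3.1]{Cim}, $\det M^\lambda=\big(\sum_\alpha(-1)^{q_\lambda(\alpha)}Z_\alpha\big)^2$, where $q_\lambda$ is the quadratic form of $\lambda$ and
$Z_\alpha$ is the sum of the weights of the even subgraphs in the homology class $\alpha$. By Parseval's identity, $\sum_\lambda\det M^\lambda$ is the sum of the squares
of the $2^{2g}$ periodic and antiperiodic high temperature expansions. Therefore
\[
\En(\emptyset)=\sum_e|J_e|+\lim_{\beta\to\infty}\frac{1}{2\beta}\log\sum_\lambda\det M^\lambda .
\]

Let us return to an arbitrary $H$. Give each edge $e$ a resistance $r_e>0$ and an orientation, from $e^-$ to $e^+$. The divergence of $\phi\in\R^E$ at $x$ is
$\sum_{e^-=x}\phi_e-\sum_{e^+=x}\phi_e$. For $\rho\in\R^V$ with $\sum_x\rho_x=0$, set
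\[
\|\rho\|^2=\min\Big\{\sum_e r_e\phi_e^2\;\Big|\;\text{$\phi$ has divergence $\rho$}\Big\}.
\]
This is the variance of $\sum_x\rho_x\varphi_x$ for the Gaussian free field $\varphi$ on $H$. By Thomson's principle, $\|\delta_x-\delta_y\|^2$ is the effective
resistance $R(x,y)$.

\begin{theorem}
\label{thm:main}
Let the $J_e$ be independent centered Gaussian variables with variances $r_e$. For every $S\subset V$ of odd cardinality and every $\rho\in\R^V$ with $\sum_x\rho_x=0$,
\[
\EE\exp\Big(\sum_{x\in V}\rho_x\,\En(S+x)\Big)\le\exp\big(2\|\rho\|^2\big).
\]
Moreover, for all $x,y\in V$,
\[
\sup_{t\neq 0}\,t^{-2}\log\EE\,e^{tD(x,y)}=2R(x,y).
\]
\end{theorem}

In particular, $\EE D(x,y)^2\le 4R(x,y)$ and $\PP(D(x,y)\ge s)\le e^{-s^2/8R(x,y)}$ for $s\ge0$ and $x\neq y$.

For planar graphs, the theorem can be phrased without defects. Let $u\neq v$ be two vertices of a connected plane graph $G$, and let $m^\pm$ be the maximum of the
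sum $\sum_{e=zz'}J_e\sigma_z\sigma_{z'}$ under the constraint $\sigma_u\sigma_v=\pm1$. Then $G$ acts on these two spins as a single edge with coupling
$J_\eff=(m^+-m^-)/2$.

\begin{corollary}
\label{cor:planar}
Assume that $u$ and $v$ lie on a common face, and that the $J_e$ are independent centered Gaussian variables. Let $C_\eff$ be the effective conductance between $u$ and $v$
when each edge $e$ of $G$ has conductance $\mathrm{Var}(J_e)$. Then $C_\eff$ is the smallest constant $C$ such that $\EE\,e^{tJ_\eff}\le e^{Ct^2/2}$ for all $t\in\R$.
\end{corollary}

\begin{proof}
Draw a new edge $e_0$ from $u$ to $v$ in their common face. Let $H$ be the dual of $G\cup e_0$ with the edge dual to $e_0$ removed, and let $x,y$ be the ends of the
removed edge. Since $e_0$ is neither a loop nor a bridge, $H$ is connected and $x\neq y$. The cuts of $G$ that do not separate $u$ from $v$ are the chains of $H$ with
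boundary $\emptyset$, and the other cuts are those with boundary $x+y$. Hence $J_\eff=-D(x,y)/2$. Similarly, the unit flows from $x$ to $y$ in $H$ are the rotated
gradients of the functions $\varphi$ on $V(G)$ with $\varphi(u)-\varphi(v)=1$. So $R(x,y)=C_\eff$ by Dirichlet's principle, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{example}
Let the couplings have variance one. For $n$ parallel edges, $J_\eff$ is Gaussian with variance $n=C_\eff$. For two edges in series,
$|J_\eff|=\min(|J_1|,|J_2|)$ has second moment $1-2/\pi$, while $C_\eff=1/2$.

Next, let $G$ be a piece of the square lattice made of $N$ rows with $L$ horizontal edges each. Either close it up into a cylinder and compare periodic with
antiperiodic boundary conditions, or identify each vertical side to a single spin and compare equal with opposite values of these two spins.
In both cases the dual resistance is $N/L$, so the domain wall energy $\Delta$ satisfies
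\[
\EE\Delta^2\le 4N/L,\qquad \PP(|\Delta|\ge s)\le 2e^{-s^2L/8N}.
\]
The classical estimate is $\EE\Delta^2\le 4N$.
\end{example}

\begin{example}
Let $H$ be the box $\{0,\dots,L\}^3$ with $r_e=1$. Then $\En$ describes the ground states of the $\Z_2$ gauge theory with Gaussian plaquette couplings, and the defects are
its monopoles. As $R(x,y)$ is bounded uniformly in $L$~\cite{CRRST}, the energy of a pair of monopoles has Gaussian tails at any distance.
If two opposite sides are contracted to vertices $x$ and $y$, then $R(x,y)\le 1/L$. So the energy of a flux line across the box is $O(L^{-1/2})$.
\end{example}

The variance bound does not require Gaussian couplings.

\begin{theorem}
\label{thm:var}
Let the $J_e$ be independent, with bounded even densities $p_e$. Assume that the numbers
\[
r_e=\EE J_e^2+\int_\R\frac{\PP(J_e>|s|)^2}{p_e(s)}\,ds
\]
are finite, where $0/0=0$. Then $\EE\big(\sum_x\rho_x\En(S+x)\big)^2\le 4\|\rho\|^2$ for all $S$ and $\rho$ as in Theorem~\ref{thm:main}.
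\end{theorem}

If $p_e$ is log-concave, then $\PP(J_e>|s|)/p_e(s)\le 1/2p_e(0)$ and $p_e(0)^2\,\EE J_e^2\ge 1/12$, so that $r_e\le 4\EE J_e^2$.
Some regularity is needed: a path of $n$ edges with couplings $\pm1$ has $|J_\eff|=1$ and $C_\eff=1/n$.

We now allow many defects, at positions that depend on the couplings. In the next two statements, $C$ is an absolute constant and $L\ge2$.

\begin{theorem}
\label{thm:many}
In the setting of Theorem~\ref{thm:main}, assume that $H$ contains the square grid $\Lambda$ with $L\times L$ vertices as a subgraph, with $r_e\le 1$ on its edges.
Then for $1\le k\le L^2$,
\[
\EE\max_{S}\big(\En(S)-\En(\emptyset)\big)\le Ck\big(1+\log(L^2/k)\big),
\]
where the maximum is over all even sets $S$ of at most $k$ vertices of $\Lambda$.
\end{theorem}

Finally, let $G$ be the plane grid with $L\times L$ square faces and independent standard Gaussian couplings. Let $A_\beta$ be the Kasteleyn matrix of its Fisher graph
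$\Gamma_G$, with the weights $x_e=\tanh(\beta J_e)$. This is the skew-symmetric matrix that is identified with the Kac-Ward matrix in~\cite[Section 4]{Cim}.
Write its eigenvalues as $\pm is_1,\dots,\pm is_n$ with $0<s_1\le\dots\le s_n$, and set
\[
\nu_k=\limsup_{\beta\to\infty}\frac{1}{\beta}\log\frac{1}{s_k}.
\]

\begin{corollary}
\label{cor:KW}
For $1\le k\le L^2$, we have $\EE\,\nu_k\le C\big(1+\log(L^2/k)\big)$.
\end{corollary}

Infinite randomness would mean that $\nu_1$ is of order $L^\psi$ for some $\psi>0$. The corollary gives $\EE\,\nu_1=O(\log L)$, together with a bound that is uniform in
the volume when $k$ is a fixed fraction of $L^2$.


\section{The combinatorial step}
\label{sec:comb}

In this section, the couplings are deterministic. A loop $e$ adds $|J_e|$ to all energies, so we may assume that $H$ has no loops. We fix $S\subset V$ of odd cardinality and
write $h(x)=\En(S+x)$.

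\subsection{Moving a defect across an edge}
\label{sub:cavity}

For $e\in E$, set
\[
a_e^\pm=\max\big\{w(\xi)-J_e\;\big|\;e\notin\xi,\ \partial\xi=S+e^\pm\big\}.
\]
These two numbers do not depend on $J_e$. According to whether an optimal chain avoids or contains $e$, we get
\[
h(e^-)=\max(a_e^-+J_e,\,a_e^+-J_e),\qquad h(e^+)=\max(a_e^++J_e,\,a_e^--J_e).
\]
If $e$ is a bridge, then exactly one of $a_e^\pm$ is $-\infty$, and $h(e^-)-h(e^+)=\pm2J_e$ with a sign that does not depend on $J$.
Let $E'$ be the set of edges that are not bridges. For $e\in E'$, both numbers are finite, and we define the {\em cavity field\/} and the {\em level\/} of $e$ by
\[
\eta_e=\tfrac12(a_e^--a_e^+),\qquad \ell_e=a_e^-+a_e^+.
\]
The two equalities above then give
\begin{equation}
\label{equ:grad}
h(e^-)-h(e^+)=|\eta_e+J_e|-|\eta_e-J_e|.
\end{equation}

Call $J$ {\em generic\/} if no non-trivial combination of the $J_e$ with coefficients in $\{0,\pm1\}$ vanishes. Distinct chains then have distinct weights, so the
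chains realizing $a_e^\pm$ are unique and locally constant. Hence $\eta_e$ is a Lipschitz function of $J$ which is linear near each generic point, and we can set
\[
n_{ef}=\partial\eta_e/\partial J_f\in\{0,\pm1\}.
\]
Note that $n_{ee}=0$. Everything rests on the following description of this matrix.

\begin{proposition}
\label{prop:block}
Let $J$ be generic. Then $n_{ef}=0$ whenever $f$ is a bridge. Furthermore, $E'$ is partitioned into classes, on each of which the level is constant, such that:
\begin{enumerate}
\item[(i)] if $e$ and $f$ are in different classes and $n_{ef}\neq0$, then $\ell_f>\ell_e$;
\item[(ii)] each class has a linear order and signs $o_e,\sigma_e\in\{\pm1\}$ such that, for $e$ and $f$ in this class, $n_{ef}=o_e\sigma_e\sigma_f$ if $e<f$ and
$n_{ef}=-o_e\sigma_e\sigma_f$ if $e>f$.
\end{enumerate}
\end{proposition}

\begin{corollary}
\label{cor:det}
Let $J$ be generic. For all $\vartheta\in[-1,1]^{E'}$ and $c\in\R^{E'}$,
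\[
\det\big(\delta_{ef}+\vartheta_e n_{ef}\big)_{e,f\in E'}\ge\prod_{e}\sqrt{1-\vartheta_e^2}
\qquad\text{and}\qquad
\sum_{e\neq f}c_ec_f\,n_{ef}n_{fe}\le\sum_e c_e^2 .
\]
\end{corollary}

\begin{proof}
List the classes by increasing level. By (i), the matrix is block triangular. By (ii), the block of a class $K$ is conjugate to $I+\mathrm{diag}(o_e\vartheta_e)\,\Sigma$,
where $\Sigma$ is the skew-symmetric matrix whose entries above the diagonal are all equal to $1$. The principal minors of $\Sigma$ are equal to $1$ in even size and to
$0$ in odd size. So the determinant of the block is
\[
\sum_{\substack{K'\subset K\\ |K'|\text{ even}}}\,\prod_{e\in K'}o_e\vartheta_e=\frac12\Big(\prod_{e\in K}(1+o_e\vartheta_e)+\prod_{e\in K}(1-o_e\vartheta_e)\Big)
\ge\prod_{e\in K}\sqrt{1-\vartheta_e^2},
\]
by the inequality of arithmetic and geometric means. For $e\neq f$, the product $n_{ef}n_{fe}$ equals $-o_eo_f$ if $e$ and $f$ are in the same class, and $0$ otherwise.
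Therefore, the left-hand side of the second inequality is $\sum_ec_e^2-\sum_K(\sum_{e\in K}o_ec_e)^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:block}}
\label{sub:proof}

Fix $e\in E'$, and let $\xi^\pm$ be the chains realizing $a_e^\pm$. Their sum has boundary $e^-+e^+$, and it contains no cycle. Indeed, adding such a cycle to both chains
would preserve their boundaries and the sum of their weights, and would therefore produce two other maximizers. A forest with exactly two vertices of odd degree is a path.
Hence
\[
C_e=\xi^-+\xi^++e
\]
is a simple cycle through $e$, and $n_{ef}\neq0$ if and only if $f\in C_e\setminus\{e\}$. In particular, $n_{ef}=0$ if $f$ is a bridge.

Let $x_0,x_1,\dots,x_m=x_0$ be the successive vertices of $C=C_e$, and let $e_i$ be its edge from $x_{i-1}$ to $x_i$, starting with $e_1=e$ and $x_0=e^-$.
Set $\sigma_f=-1$ if $f\in\xi^-$, and $\sigma_f=1$ otherwise. The two chains $\xi^\pm$ agree outside $C$ and are complementary on $C\setminus\{e\}$, so that
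\[
\ell_e=2\sum_{f\notin C}\sigma_fJ_f .
\]
We now slide the defect around $C$. The chain $\xi_i=\xi^-+e_1+\dots+e_i$ has boundary $S+x_i$, and so does $\xi_i+C$. For $1\le i\le m$, set
\[
(\zeta_i,\zeta_i')=\begin{cases}(\xi_{i-1},\ \xi_i+C)&\text{if $\sigma_{e_i}=1$,}\\ (\xi_{i-1}+C,\ \xi_i)&\text{if $\sigma_{e_i}=-1$.}\end{cases}
\]
Both chains avoid $e_i$, and their boundaries are $S+x_{i-1}$ and $S+x_i$. By direct computation,
\[
w(\zeta_i)-J_{e_i}=\tfrac12\ell_e+b_i\qquad\text{and}\qquad w(\zeta_i')-J_{e_i}=\tfrac12\ell_e-b_i,
\]
where
\[
b_i=\sigma_{e_i}\sum_{j\neq i}\sgn(j-i)\,\sigma_{e_j}J_{e_j}.
\]
These chains are competitors in the definition of $a^\pm_{e_i}$, so $\ell_{e_i}\ge\ell_e$. If equality holds, then they are the two maximizers. In this case,
$C_{e_i}=\zeta_i+\zeta_i'+e_i=C$, and
\begin{equation}
\label{equ:eta}
\eta_{e_i}=o_{e_i}b_i
\end{equation}
in a neighborhood of $J$, where $o_{e_i}=1$ if $e_i^-=x_{i-1}$ and $o_{e_i}=-1$ otherwise.

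Let us put two edges $e$ and $f$ in the same class if $\ell_e=\ell_f$ and $C_e=C_f$. We have shown that each $f\in C_e$ either is in the class of $e$ or satisfies
$\ell_f>\ell_e$, which proves (i). The class of $e$ consists of those $e_i$ with $\ell_{e_i}=\ell_e$. Order it by the index $i$. Then (ii) follows by differentiating
Equation~(\ref{equ:eta}). \qed


\section{The analytic step}
\label{sec:ana}

We first construct a function of two variables for each edge. We then use these functions as new coordinates on the space of couplings, and bound the Jacobian by means of
Corollary~\ref{cor:det}. Throughout, $\gamma_r$ denotes the centered Gaussian density with variance $r$.

\subsection{One edge}
\label{sub:edge}

\begin{lemma}
\label{lemma:edge}
Let $\tau>0$, and let $W\in C^2(\R)$ satisfy $|W'|\le c$, with $W''$ bounded. There is a $C^1$ function $u\colon\R^2\to(0,1)$ with the following properties:
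\begin{enumerate}
\item[(i)] $u(y,z)$ tends uniformly to $1$ as $z-y\to+\infty$, and to $0$ as $z-y\to-\infty$;
\item[(ii)] the functions $P=\partial_zu$ and $Q=-\partial_yu$ are positive, and
\[
\sqrt{P(y,z)Q(y,z)}\ge\gamma_\tau(z-y)\exp\big(W(z)-W(y)-\tau c^2/2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a standard Brownian motion, let $Y^y$ be the solution of
\[
Y^y_s=y+B_s+\int_0^sW'(Y^y_{s'})\,ds',
\]
and set $u(y,z)=\PP(Y^y_\tau\le z)$. Property (i) holds since $|Y^y_\tau-y-B_\tau|\le c\tau$.

For each path $B$, the map $y\mapsto Y^y_\tau$ is an increasing homeomorphism of $\R$. Its inverse is $z\mapsto\widehat Y^z_\tau$, where $\widehat Y^z$ starts from $z$
and solves the same equation with the drift $-W'$ and the Brownian motion $s\mapsto B_{\tau-s}-B_\tau$. This gives Siegmund's duality
$u(y,z)=\PP(\widehat Y_\tau^z\ge y)$. Thus $P(y,\cdot)$ is the density of $Y^y_\tau$, and $Q(\cdot,z)$ is the density of $\widehat Y^z_\tau$.

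Let $X$ be a Brownian bridge from $y$ to $z$ in time $\tau$. By the formulas of Girsanov and It\^o, and by reversing the bridge in the second case, these densities are
\begin{align*}
P(y,z)&=\gamma_\tau(z-y)\,e^{W(z)-W(y)}\;\EE\exp\Big(-\frac12\int_0^\tau(W'^2+W'')(X_s)\,ds\Big),\\
Q(y,z)&=\gamma_\tau(z-y)\,e^{W(z)-W(y)}\;\EE\exp\Big(-\frac12\int_0^\tau(W'^2-W'')(X_s)\,ds\Big).
\end{align*}
Both are positive and continuous in $(y,z)$, so $u$ is $C^1$. By the Cauchy-Schwarz inequality, the geometric mean of the two expectations is at least
$\EE\exp(-\frac12\int_0^\tau W'(X_s)^2ds)\ge e^{-\tau c^2/2}$.
\end{proof}

\subsection{The change of variables}
\label{sub:change}

We prove a slightly stronger form of the inequality, in which the edges that carry no flow have arbitrary couplings. It will be needed in Section~\ref{sec:many}.

\begin{proposition}
\label{prop:frozen}
Let $F\subset E$. Assume that the $J_e$ with $e\in F$ are independent centered Gaussian variables with variances $r_e$, and that the other couplings are fixed real numbers.
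Then for all $\phi\in\R^F$,
\[
\EE\exp\Big(\sum_{e\in F}\phi_e\big(h(e^-)-h(e^+)\big)\Big)\le\exp\Big(2\sum_{e\in F}r_e\phi_e^2\Big).
\]
\end{proposition}

\begin{proof}
A bridge $e\in F$ contributes the term $\pm2\phi_eJ_e$. By Equation~(\ref{equ:grad}) and Proposition~\ref{prop:block}, no other term depends on $J_e$, so this bridge
contributes exactly the factor $\exp(2r_e\phi_e^2)$. We may thus assume that $F\subset E'$. By continuity and Fatou's lemma, we may also assume that the family of fixed
couplings is generic, so that $J$ is generic for almost every point of $\R^F$.

For $\varepsilon>0$, set $W_e(s)=\phi_e\sqrt{s^2+\varepsilon}$. By Equation~(\ref{equ:grad}) and Fatou's lemma again, it is enough to show that
\begin{equation}
\label{equ:goal}
\int_{\R^F}\prod_{e\in F}\gamma_{r_e}(J_e)\exp\Big(W_e(\eta_e+J_e)-W_e(\eta_e-J_e)-2r_e\phi_e^2\Big)\,dJ\le1 .
\end{equation}
Let $u_e$ be given by Lemma~\ref{lemma:edge} for $W=W_e$, $c=|\phi_e|$ and $\tau=4r_e$. Consider the locally Lipschitz map
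\[
U\colon\R^F\to(0,1)^F,\qquad U_e(J)=u_e\big(\eta_e(J)-J_e,\ \eta_e(J)+J_e\big).
\]
Write $P_e$ and $Q_e$ for the values at this point of the functions in the lemma. If $J$ is generic, then
\[
\frac{\partial U_e}{\partial J_f}=(P_e+Q_e)\big(\delta_{ef}+\vartheta_en_{ef}\big),\qquad\text{where}\quad\vartheta_e=\frac{P_e-Q_e}{P_e+Q_e}\in(-1,1).
\]
Applying Corollary~\ref{cor:det} with $\vartheta_e=0$ for $e\notin F$, we obtain
\[
\det DU\ge\prod_{e\in F}(P_e+Q_e)\sqrt{1-\vartheta_e^2}=\prod_{e\in F}2\sqrt{P_eQ_e}.
\]
Since $2\gamma_{4r}(2s)=\gamma_r(s)$, Lemma~\ref{lemma:edge} shows that the last product is at least the integrand in~(\ref{equ:goal}). It only remains to check that
$\int\det DU\le1$.

Let $\chi\colon\R^F\to[0,1]$ be continuous with support in a cube $K=[\delta,1-\delta]^F$, where $\delta>0$. By property (i), there is $T>0$ such that $U_e<\delta/2$ when $J_e\le-T$, and
$U_e>1-\delta/2$ when $J_e\ge T$. On $[-T,T]^F$, consider the linear homotopy from $U$ to the affine map $J\mapsto(\frac12+\frac{J_e}{2T})_e$. During this homotopy, the
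image of the boundary stays away from $K$. So $U$ has degree one over $K$. As $\chi(U)$ vanishes outside $[-T,T]^F$, the degree formula gives
\[
\int_{\R^F}\chi(U)\det DU\,dJ=\int_{\R^F}\chi\le1 .
\]
(This formula passes from smooth to Lipschitz maps by mollification, since the maps converge uniformly, and their derivatives converge boundedly almost everywhere.)
Finally, $\det DU\ge0$ almost everywhere, so we can let $\chi$ increase to the indicator function of $(0,1)^F$. This proves~(\ref{equ:goal}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\phi$ has divergence $\rho$, then
\begin{equation}
\label{equ:flow}
\sum_x\rho_xh(x)=\sum_e\phi_e\big(h(e^-)-h(e^+)\big).
\end{equation}
The first assertion is therefore Proposition~\ref{prop:frozen} with $F=E$ and the minimizing flow. Taking $S=\{x\}$ and $\rho=t(\delta_y-\delta_x)$, we get
$\EE e^{tD}\le e^{2t^2R}$, where $D=D(x,y)$ and $R=R(x,y)$.

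For the converse, let $\phi$ be the unit current from $x$ to $y$, let $t>0$, and set $m_e=2tr_e|\phi_e|$. Every chain with boundary $x+y$ contains a path from $x$ to $y$.
Along this path, the sum of the numbers $r_e|\phi_e|$ is at least the potential difference $R$. As the couplings $m_e$ are non-negative, this gives $-D(m)\ge4tR$.
Moreover, $|D(J+m)-D(m)|\le2\sum_e|J_e|$. Translating the Gaussian measure by $m$ and using Jensen's inequality, we find
\[
\log\EE e^{-tD}\ge-t\,\EE D(J+m)-\sum_e\frac{m_e^2}{2r_e}\ge 4t^2R-2t\sum_e\EE|J_e|-2t^2R .
\]
Dividing by $t^2$ and letting $t\to\infty$ concludes the proof.
\end{proof}

\subsection{Other distributions}
\label{sub:other}

The second inequality of Corollary~\ref{cor:det} leads to a separate argument for the variance.

\begin{proof}[Proof of Theorem~\ref{thm:var}]
We start again from Equation~(\ref{equ:flow}). The term of a bridge is centered, independent of the others, and has variance at most $4r_e\phi_e^2$.
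So it is enough to treat the sum over $E'$.

Set $\psi(s,\eta)=|\eta+s|-|\eta-s|$ and $\psi_e=\psi(J_e,\eta_e)$. The function $\psi$ is odd in $s$, and $|\psi|\le2|s|$. Define
\[
\Psi_e(J)=\int_{J_e}^\infty\psi(s,\eta_e)\,p_e(s)\,ds=\int_{|J_e|}^\infty\psi(s,\eta_e)\,p_e(s)\,ds .
\]
This function is locally Lipschitz, and $|\Psi_e|\le g_e(J_e)$, where $g_e(s)=2\int_{|s|}^\infty s'p_e(s')\,ds'$ is integrable and vanishes at infinity.
Write $T_e(s)=\int_{|s|}^\infty p_e$. For $f\neq e$, we have almost everywhere
\[
\partial_e\Psi_e=-\psi_e\,p_e(J_e),\qquad\partial_f\Psi_e=\kappa_e\,n_{ef},
\]
where $\partial_e=\partial/\partial J_e$ and $\kappa_e=2T_e(\max(|J_e|,|\eta_e|))\le2T_e(J_e)$.

Fix $e\neq f$ and all the other couplings, and apply Stokes' formula to the form $\Psi_e\,d\Psi_f$ on the square $|J_e|,|J_f|\le s$.
Each side $J_e=\pm s$ contributes at most $2g_e(s)\EE|J_f|$, and each side $J_f=\pm s$ at most $2T_f(s)\int g_e$. Both bounds tend to zero as $s\to\infty$.
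Hence the integrable functions $\partial_e\Psi_e\,\partial_f\Psi_f$ and $\partial_f\Psi_e\,\partial_e\Psi_f$ have the same integral over $\R^2$.
Since $r_e$ is finite, $\kappa_e$ vanishes almost everywhere on $\{p_e(J_e)=0\}$. With $k_e=\kappa_e/p_e(J_e)$, we therefore get
\[
\EE[\psi_e\psi_f]=\EE[k_ek_f\,n_{ef}n_{fe}].
\]
Corollary~\ref{cor:det} with $c_e=\phi_ek_e$ now yields
\[
\EE\Big(\sum_{e\in E'}\phi_e\psi_e\Big)^2\le\sum_{e\in E'}\phi_e^2\big(\EE\psi_e^2+\EE k_e^2\big)\le4\sum_{e\in E'}r_e\phi_e^2 .\qedhere
\]
\end{proof}


\section{Many defects and the Kac-Ward matrix}
\label{sec:many}

\subsection{Proof of Theorem~\ref{thm:many}}
\label{sub:many}

The idea is to charge a price $t\ge0$ for each defect, and to show that the defects that are still profitable lie far apart. Set
\[
g(t)=\max_S\big(\En(S)-\En(\emptyset)-t|S|\big),
\]
the maximum being over all even sets of vertices of $\Lambda$. Let $S_t$ be the first maximizer in some fixed enumeration.

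Let $H_t$ be obtained from $H$ by adding one vertex, joined to each vertex of $\Lambda$ by an edge with the fixed coupling $t/2$. The energy in $H_t$ of an even set
$A\subset V$ is
\[
\En_t(A)=\frac{tL^2}{2}+\max_S\big(\En(A+S)-t|S|\big).
\]
If two distinct vertices $x$ and $y$ belong to $S_t$, then the choice $S=S_t+x+y$ shows that $\En_t(x+y)\ge\En_t(\emptyset)+2t$. Let us apply
Proposition~\ref{prop:frozen} to the graph $H_t$, the odd set $\{x\}$, and the multiples of the unit current between $x$ and $y$ in $H$. By Markov's inequality,
\begin{equation}
\label{equ:pair}
\PP(x,y\in S_t)\le\exp\big(-t^2/2R(x,y)\big).
\end{equation}

There is an absolute constant $c_0$ such that all effective resistances in the $\ell\times\ell$ grid with unit resistances are at most $c_0\log\ell$, for
$\ell\ge2$ (see~\cite{CRRST}). By Rayleigh's monotonicity, $R(x,y)\le c_0\log\ell$ for all $x,y\in\Lambda$ with $\|x-y\|_\infty<\ell$.
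Set $c=(2c_0)^{-1/2}$ and $\ell=\lfloor e^{ct/2}\rfloor$. If $\ell\ge2$, then~(\ref{equ:pair}) gives $\PP(x,y\in S_t)\le\ell^{-4}$ for all such pairs. We claim that
\begin{equation}
\label{equ:density}
\EE|S_t|\le5L^2/\ell^2\le20L^2e^{-ct}.
\end{equation}
This is trivial if $\ell=1$. If $2\le\ell\le L$, cut $\Lambda$ into at most $4L^2/\ell^2$ rectangles with at most $\ell$ vertices on each side. The number $m$ of points of $S_t$ in a
rectangle satisfies $m\le1+m(m-1)$, so $\EE|S_t|\le4L^2/\ell^2+L^2\ell^2\ell^{-4}$. If $\ell>L$, we use that $|S_t|$ is even, so that
$\EE|S_t|\le\EE\,|S_t|(|S_t|-1)\le L^4\ell^{-4}$. This proves the claim.

The function $g$ is continuous and piecewise linear, it vanishes for large $t$, and its slope is $-|S_t|$ away from finitely many points. By~(\ref{equ:density}),
\[
\EE g(t)=\int_t^\infty\EE|S_s|\,ds\le\frac{20}{c}L^2e^{-ct}.
\]
Finally, $\En(S)-\En(\emptyset)\le g(t)+tk$ for all even $S\subset\Lambda$ with $|S|\le k$. The theorem follows by taking $t=c^{-1}\log(L^2/k)$. \qed

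\subsection{Proof of Corollary~\ref{cor:KW}}
\label{sub:KW}

We need one direction of the correspondence between small eigenvalues and optimized defects described in~\cite{PMMF}, and we prove it directly.
Recall from~\cite[Section 4.1]{Cim} that the plane graph $\Gamma=\Gamma_G$ is obtained by replacing each vertex of $G$ by a cluster whose edges have weight $1$.
A set of edges of $G$ at a vertex extends to a matching covering its cluster in exactly one way if it has even cardinality, and in no way otherwise.
By Kasteleyn's theorem, $|\Pf(A_\beta)|$ is then equal to
\begin{equation}
\label{equ:Z}
Z(x)=2^{-|V(G)|}\sum_{\sigma}\prod_{e=uv}(1+x_e\sigma_u\sigma_v)>0.
\end{equation}
Let $H$ be the dual of $G$. It consists of the $L\times L$ grid $\Lambda$ and of one more vertex for the outer face. Let $\mu$ be the maximum of
$\En(S)-\En(\emptyset)$ over the even sets $S$ of at most $8k$ vertices of $H$. Below, the constants in $O(\cdot)$ may depend on $L$, but not on $\beta$.

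\begin{lemma}
\label{lemma:minor}
Let $I$ be a set of $2k$ vertices of $\Gamma$, and let $A_\beta^I$ be obtained from $A_\beta$ by removing the corresponding rows and columns.
Then $|\Pf(A_\beta^I)|=O(e^{\beta\mu})\,|\Pf(A_\beta)|$.
\end{lemma}

\begin{proof}
Let $V_I$ be the set of vertices of $G$ whose cluster meets $I$, and let $F$ be the set of edges of $G$ incident to $V_I$. At most $8k$ faces of $G$ are incident to $V_I$.
For each vertex of $I$, choose an adjacent face of $\Gamma$, and join it to a face of $G$ incident to $V_I$ by a dual path that only crosses edges of its cluster.
Then pair up the resulting faces by paths in $H$. Let $X$ be the set of edges of $\Gamma$ crossed an odd number of times by all these paths.

The relative sign in $\Pf(A_\beta^I)$ of two perfect matchings of $\Gamma\setminus I$ is a product over the cycles $C$ of their sum. By Kasteleyn's rule~\cite{Kas}, the
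factor of $C$ is $-1$ exactly when $C$ encloses an odd number of vertices of $\Gamma$. The enclosed vertices outside $I$ are matched among themselves. So this happens exactly
when $C$ encloses an odd number of vertices of $I$, that is, when $|C\cap X|$ is odd. Therefore,
\[
\Pf(A_\beta^I)=\pm\sum_M(-1)^{|M\cap X|}\prod_{e\in M}x_e,
\]
the sum being over the perfect matchings of $\Gamma\setminus I$.

Let $\tilde x$ be obtained from $x$ by changing the signs on $X$. Fix the restriction of $M$ to $F$ and to the clusters of $V_I$. Up to a factor of modulus at most one, the
remaining sum is the total $\tilde x$-weight of the subgraphs of $G\setminus F$ with a prescribed set $O$ of vertices of odd degree. This is equal to
\[
2^{-|V(G)|}\sum_\sigma\prod_{v\in O}\sigma_v\prod_{e=uv\notin F}(1+\tilde x_e\sigma_u\sigma_v).
\]
As the last product is positive, the modulus of this expression is at most its value for $O=\emptyset$. That value is the average of $Z(x')$ over the weights $x'$ obtained
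from $\tilde x$ by changing signs on a subset of $F$. Each such $x'$ comes from the couplings $J$ by changing the signs on a chain of $H$, whose boundary consists of faces
incident to $V_I$. Since $1+x_e\sigma_u\sigma_v=e^{\beta J_e\sigma_u\sigma_v}/\cosh(\beta J_e)$, Equation~(\ref{equ:Z}) gives $Z(x')\le2^{|V(G)|}e^{\beta\mu}Z(x)$.
\end{proof}

Comparing the coefficients of $z^{2k}$ on both sides of $\det(z+A_\beta)=\prod_j(z^2+s_j^2)$, we see that
\[
\sum_{|I|=2k}\Pf(A_\beta^I)^2\ge s_{k+1}^2\cdots s_n^2\ge s_k^{-2k}\,\Pf(A_\beta)^2 .
\]
By Lemma~\ref{lemma:minor}, it follows that $\nu_k\le\mu/k$. To take care of the outer face, fix an edge $e_0$ of $H$ joining it to $\Lambda$. If $S$ contains the outer face,
then $S+\partial e_0$ is a subset of $\Lambda$ with at most $|S|$ elements, whose energy differs from $\En(S)$ by at most $2|J_{e_0}|$. Theorem~\ref{thm:many}, applied with
$\min(8k,L^2)$ defects, thus gives
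\[
\EE\mu\le8Ck\big(1+\log(L^2/k)\big)+2,
\]
and Corollary~\ref{cor:KW} is proved. \qed

\begin{remark}
At positive temperature, Equation~(\ref{equ:grad}) remains true for the free energies, with $\beta^{-1}\log\cosh(\beta\,\cdot)$ in place of the absolute value, and
Lemma~\ref{lemma:edge} applies to this function. What is missing is a substitute for Proposition~\ref{prop:block}, since $n_{ef}$ becomes an average over many cycles.
We do not know whether the variance bound of Theorem~\ref{thm:main} holds at all temperatures.
\end{remark}


\end{document}
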